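\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,a4wide,hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bD}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fS}{\mathfrak S}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sE}{\mathsf E}
\newcommand{\sT}{\mathsf T}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Sub}{\mathsf{Sub}}
\newcommand{\Isog}{\mathsf{Isog}}
\newcommand{\Lie}{\operatorname{\mathsf{Lie}}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Spec}{\operatorname{\mathsf{Spec}}}
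\newcommand{\Av}{\mathsf{Av}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\tr}{\operatorname{\mathsf{tr}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Algebras of isogeny correspondences in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the ring of \textit{isogeny correspondences} of $d$-dimensional commutative formal groups in characteristic $p$, in every codimension and modulo rational equivalence. It is the algebra of symmetric tensors of order $d$ over the quantum plane $\varphi x=px\varphi$, and it acts faithfully on characteristic classes by Macdonald operators with both parameters equal to $p$. We then consider a compact unitary Shimura variety of signature $(d,h-d)$ at a prime of degree one. We show that the Chow motive of its reduction is a module over the endomorphism algebra of the $d$-th exterior power bundle on the stack of pairs $(\Phi,N)$ with $\Phi N=pN\Phi$. The Hecke operators and the Frobenius come from $\Phi$, and the Chern classes of the Hodge bundle come from $N$. This extends the Eichler--Shimura congruence relation to all codimensions, and proves for Chow groups the bound on the Lefschetz operator suggested by Arthur's $\mathsf{SL}_2$.
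\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this work we compute the ring of \textit{isogeny correspondences} of commutative formal groups in characteristic $p$. Its elements are cycle classes of arbitrary codimension on the moduli stack of isogenies, and its product is induced by composition. On moduli spaces of isogenies of abelian varieties, the cycles of top dimension have been studied since the work of Eichler and Shimura: they are the subject of the congruence relations. As far as we know, the multiplicative structure in positive codimension has remained undetermined as soon as the formal group has dimension at least two. We settle this problem for formal groups of every dimension. We then use the answer to lift to Chow motives the relations between Hecke operators, Frobenius and Chern classes which are expected in the cohomology of unitary Shimura varieties.

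We begin by explaining the product, and why the classical method sees only its top-dimensional part.

\subsection{Review of the convolution product of isogenies}

Let $S$ be a smooth moduli space in characteristic $p$, carrying a $p$-divisible group or a formal group $X$. Pairs consisting of a point of $S$ and a finite subgroup scheme $G\subset X$ form a correspondence
\[
S\xleftarrow{\ s\ }\Isog\xrightarrow{\ t\ }S\ ,\qquad s(X,G)=X\ ,\quad t(X,G)=X/G\ .
\]
The fiber product $\Isog\times_S\Isog$ parameterizes flags $G_1\subset G_2\subset X$. Two cycles on $\Isog$ are multiplied by forming their refined intersection on this fiber product and then forgetting $G_1$. This is a Hall product for finite commutative group schemes. The refinement is necessary, because the spaces of flags have excess dimension. For instance, the flags of length $2m$ in the square of a supersingular elliptic curve form a variety of dimension at least $m$.

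When the ordinary locus is dense in $\Isog$, a cycle of top dimension is determined by its multiplicities there, and products are computed by counting subgroups of finite abelian groups. This method loses all Chern classes of $\Lie X$, which are torsion on the ordinary locus. Their products with the top-dimensional cycles are supported where the fibers of $s$ may have positive dimension.

\subsection{Main results}

Throughout, Chow groups have rational coefficients.

\subsubsection*{Formal groups}

Fix $d\ge1$. In \S\ref{s:algebra} we define the convolution algebra $\cH=\bigoplus_{n,j}\cH_n^j$. Here $\cH_n^j$ is the group of cycle classes of codimension $j$ on the stack of isogenies of degree $p^n$ between $d$-dimensional commutative formal groups. It contains the Chern classes $c_r$ of the Lie algebra, and the classes $\sE_r$ of the isogenies whose kernel has order $p^r$ and is killed by Frobenius. Set
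\[
\bA\coloneqq\Q\langle x,\varphi\rangle/(\varphi x-px\varphi)\ ,\qquad \bD\coloneqq(\bA^{\otimes d})^{\fS_d}\ .
\]
We write $x_i,\varphi_i$ for the generators of the $i$-th factor, and $e_r$ for the elementary symmetric polynomials.

\begin{theorem}[see Theorem~\ref{thm:formal}]\label{thm:A}
There is an isomorphism of bigraded algebras $\cH\simeq\bD$ which sends $c_r$ to $e_r(x_1,\dots,x_d)$ and $p^{\binom r2}\sE_r$ to $e_r(\varphi_1,\dots,\varphi_d)$.
\end{theorem}

The algebra $\bD$ is the polynomial part of the spherical double affine Hecke algebra of $\GL_d$ with both parameters equal to $p$. The proof plays two estimates against each other. A refinement of Lazard's extension theorem gives a stratification of the stack of isogenies, and hence an upper bound for $\dim\cH^j_n$. On the other hand, the $\sE_r$ act on characteristic classes as Macdonald operators, and this gives a lower bound. The two bounds agree, so no excess intersection has to be computed.

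\subsubsection*{Shimura varieties}

Let $1\le d\le h$, let $V\coloneqq\Q^h$, and set
\[
\cV\coloneqq\{(\Phi,N)\in\GL_h\times\gl_h : \Phi N=pN\Phi\}\ ,\qquad
\cE\coloneqq\big(\cO(\cV)\otimes\End(\Lambda^dV)\big)^{\GL_h}\ .
\]
The algebra $\cE$ is graded by the degree in $N$. Let $S$ be the good reduction of a compact unitary Shimura variety of PEL type, and let $X$ be the $p$-divisible group attached to a prime of degree one above $p$. Let $h$ and $d$ be its height and dimension (see Example~\ref{ex:shimura}). Denote by $\sT_j$ the specialization of the Hecke correspondence given by the subgroups of $X[p]$ of order $p^j$.

\begin{theorem}[see Theorem~\ref{thm:shimura}]\label{thm:B}
There is a unique homomorphism of graded algebras from $\cE$ to the ring of Chow correspondences $\CH^{\dim S+\ast}(S\times S)$ such that, for a variable $Z$,
\begin{equation}\label{eq:assignment}
\begin{aligned}
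\det(1+Z\Phi)&\longmapsto\textstyle\sum_jp^{\binom j2}\,\sT_j\,Z^j\ ,\\
\Lambda^d(1+Z\Phi)&\longmapsto\textstyle\sum_rp^{\binom r2}\,\sE_r\,Z^r\ ,\\
\Lambda^d(1+ZN)&\longmapsto\textstyle\sum_rc_r(\Lie X)\,Z^r\ .
\end{aligned}
\end{equation}
\end{theorem}

The correspondence $\sE_d$ is the partial Frobenius at the chosen prime. Thus the Cayley--Hamilton identity for $\Lambda^d\Phi$ becomes the usual congruence relation. Every identity which also involves $N$ becomes a rational equivalence in higher codimension.

For example, let $\alpha$ be a multiset of $h$ nonzero complex numbers. Consider all decompositions of $\alpha$ into strings $\{z_i,pz_i,\dots,p^{m_i-1}z_i\}$, and all integers $0\le d_i\le m_i$ with $\sum d_i=d$. Let $\ell(\alpha)$ be the maximum of $\sum d_i(m_i-d_i)$.

\begin{corollary}[see \S\ref{ss:proofs}]\label{cor:C}
\hfill
\begin{enumerate}
\item Let $\mathsf D$ be the Hecke operator corresponding to the function $\prod_{i\ne j}(\alpha_i-p\alpha_j)$ of the eigenvalues of $\Phi$. Then $\mathsf D\circ c_r(\Lie X)=0$ in $\CH^{\dim S+r}(S\times S)$ for all $r\ge1$.
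\item Let $Y$ be a smooth variety. Let $\gamma\in\CH^\ast(S\times Y)\otimes\C$ be a generalized eigenvector of the operators $p^{\binom j2}\sT_j$, with eigenvalues $e_j(\alpha)$. Then every homogeneous polynomial of degree greater than $\ell(\alpha)$ in the Chern classes of $\Lie X$ annihilates $\gamma$.
\end{enumerate}
\end{corollary}

According to Arthur \cite{Arthur} and Kottwitz \cite{KottwitzAA}, the cohomology of $S$ should be built from the representation $\Lambda^dV$, with the Lefschetz operator acting through a nilpotent $N$ as above. Beilinson's conjecture that rational and numerical equivalence agree over finite fields then suggests that the resulting identities hold in Chow groups. Theorem~\ref{thm:B} establishes these identities unconditionally, and without automorphic input.

\begin{remark}
Theorem~\ref{thm:A} is a complete description. In Theorem~\ref{thm:B} we construct a homomorphism, and we make no claim about its kernel for a given $S$. We do not treat primes of higher degree or Shimura varieties of other types.
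\end{remark}

\subsection{Historical background}

Rings of top-dimensional cycles on spaces of $p$-isogenies were introduced by Faltings and Chai \cite[Chapter~VII]{FC}. They were used to prove congruence relations by Wedhorn \cite{Wedhorn}, B\"ultel \cite{Bultel}, Moonen \cite{Moonen} and B\"ultel--Wedhorn \cite{BW}, among others. Our \S\ref{ss:top} follows their method, and its only purpose is to fix the normalizations we need. For $d=1$, Theorem~\ref{thm:B} is an easy consequence of the congruence relation and of the formula $F^\ast c_1=pc_1$. At the other extreme, where the isogeny is trivial and the codimension is arbitrary, Brokemper \cite{Brokemper} computed the Chow ring of the stack of truncated Barsotti--Tate groups.

Xiao and Zhu \cite{XZ} constructed an action of the degree zero part of $\cE$ on $\ell$-adic cohomology, for Shimura varieties of Hodge type. Its compatibility with the Hecke action is due to Wu \cite{Wu}, and a motivic version of their construction was given by van den Hove \cite{vdH}. With $\ell$-adic coefficients, we expect an action of the whole of $\cE$ to follow from Zhu's tame categorical local Langlands correspondence \cite{Zhu}. We have not attempted a comparison. Theorem~\ref{thm:B} concerns cycles modulo rational equivalence, and it identifies the generators explicitly.

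Our strategy for Theorem~\ref{thm:A} has a precedent over $\C$. Braverman, Finkelberg and Nakajima \cite{BFN} study the convolution algebras defining Coulomb branches through a stratification by dominant coweights, together with difference operators attached to the minuscule ones. For the adjoint representation this yields spherical Cherednik algebras \cite{KN}. Closely related algebras arise from the two-dimensional Hall product on commuting varieties \cite{SV}. In those settings the parameters are equivariant ones. Here they are supplied by the Frobenius.

\subsection{Outline}

In \S\ref{s:moduli} we stratify the moduli of formal groups equipped with a finite subgroup. In \S\ref{s:algebra} we construct $\cH$ and prove Theorem~\ref{thm:A}. In \S\ref{s:covariants}, which is pure invariant theory, we present $\cE$ by generators and relations. Theorem~\ref{thm:B} and Corollary~\ref{cor:C} are proved in \S\ref{s:shimura}.

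\subsection{Notation and conventions}

The field $k$ is algebraically closed of characteristic $p$, and $F$ denotes Frobenius. A \textit{formal group} is a commutative formal Lie group of dimension $d$. For a formal group $X$ over a $k$-scheme $T$, we let $\Sub_n(X)$ be the projective $T$-scheme of finite locally free subgroups of $X[F^n]$ of order $p^n$. Over a field, every subgroup of order $p^n$ lies in $X[F^n]$. The quotient of $X$ by such a subgroup is again a formal group \cite[Chapter~V]{Zink}.

We use bivariant Chow groups \cite[Chapter~17]{Fulton} in the category of quasi-projective $k$-schemes, and equivariant Chow groups \cite{EG}. If $T$ is smooth of pure dimension, capping with $[T]$ identifies $\CH^j(Y\to T)$ with $\CH_{\dim T-j}(Y)$ \cite[Proposition~17.4.2]{Fulton}.

For a unital $\Q$-algebra $A$ and $a\in A$, we put $a^{(m)}\coloneqq\sum_{i=1}^m1\otimes\dots\otimes a\otimes\dots\otimes1$, with $a$ in the $i$-th place. These elements generate the algebra $(A^{\otimes m})^{\fS_m}$, as one sees by induction on the number of factors different from $1$ in a symmetrized tensor.

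\section{Moduli of formal groups with a finite subgroup}\label{s:moduli}

The aim of this section is to bound the Chow groups of a finite type model of the stack of isogenies.

\subsection{Buds and symmetric cocycles}

Let $u,v,w$ be $d$-tuples of variables. A \textit{$b$-bud} over a $k$-algebra is a $d$-tuple $f(u,v)$ of polynomials, taken modulo terms of degree $>b$, such that
\[
f(u,0)=u\ ,\qquad f(u,v)=f(v,u)\ ,\qquad f(f(u,v),w)=f(u,f(v,w))\ .
\]
A \textit{symmetric cocycle} is a polynomial $c(u,v)$ such that $c(u,v)=c(v,u)$ and
\begin{equation}\label{eq:cocycle}
c(u,v)+c(u+v,w)=c(v,w)+c(u,v+w)\ .
\end{equation}

\begin{theorem}[Lazard \cite{Lazard}; see also {\cite[Chapter~II]{Haz}}]\label{thm:lazard}
Let $b\ge2$. Every $(b-1)$-bud extends to a $b$-bud. The extensions form a torsor under the group of $d$-tuples of homogeneous symmetric cocycles of degree $b$.
\end{theorem}

In particular the scheme $L^b$ of $b$-buds is an affine space. If $q_1,\dots,q_d$ are powers of $p$, possibly equal to $1$, then \eqref{eq:cocycle} makes sense modulo $(u_j^{q_j},v_j^{q_j},w_j^{q_j})_j$. We shall need the following classical fact, for which we include a proof.

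\begin{lemma}\label{lem:cocycle}
Let $A$ be a $k$-algebra and $b\ge2$. Every homogeneous symmetric cocycle $c$ of degree $b$ in $A[u,v]/(u_j^{q_j},v_j^{q_j})_j$ lifts to a homogeneous symmetric cocycle in $A[u,v]$.
\end{lemma}

\begin{proof}
The conditions are linear and defined over $k$, so we may take $A=k$. Setting $v=0$ in \eqref{eq:cocycle} shows that $c(u,0)=0$. The cocycle defines a commutative extension of $H\coloneqq\prod_j\alpha_{q_j}$ by $\mathbb G_a$, with a section $\sigma$. If $H=H'\times H''$, then $\sigma(u',0)+\sigma(0,u'')$ is another section. Its cocycle is $c|_{H'}+c|_{H''}$, and it differs from $\sigma$ by the homogeneous function $c((u',0),(0,u''))$. Since coboundaries lift, we are reduced to $d=1$. Write $q=q_1$.

Suppose $b\le q$, and lift $c$ to the polynomial whose exponents are all less than $q$. The difference between the two sides of \eqref{eq:cocycle} has degree $b$ and lies in $(u^q,v^q,w^q)$. Hence it is a linear combination of $u^q,v^q,w^q$. It vanishes when two of the variables are zero, so it is zero.

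Suppose $b>q$. We show that $c=0$ by induction on $q$, the case $q=1$ being trivial. The coefficient of $v$ in $c$ is a multiple of $u^{b-1}=0$. Comparing coefficients of $w$ in \eqref{eq:cocycle} therefore gives $\partial_vc=0$, and $\partial_uc=0$ by symmetry. So either $c=0$, or $c=c'(u^p,v^p)$ for a symmetric cocycle $c'$ of degree $b/p$ modulo $(u^{q/p},v^{q/p})$. The induction hypothesis applies to $c'$.
\end{proof}

\subsection{Buds with a prescribed subgroup}

Let $\mu=(\mu_1\ge\dots\ge\mu_d\ge0)$ be a partition. Put
\[
q_{ij}\coloneqq p^{\max(\mu_j-\mu_i,\,0)}\ ,\qquad J_i(u)\coloneqq(u_1^{q_{i1}},\dots,u_d^{q_{id}})\ .
\]
Note that $q_{ii}=1$ and $q_{ij}q_{jl}\ge q_{il}$. We call a bud \textit{$\mu$-admissible} if $f_i\in J_i(u)+J_i(v)$ for all $i$. This amounts to the vanishing of certain coefficients, so it defines a closed subscheme $L^b_\mu\subset L^b$. Let $M_\mu\subset\GL_d$ be the block diagonal subgroup whose blocks are the level sets of $\mu$. It acts on $L^b_\mu$ by linear changes of coordinates.

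The next statement is the geometric input of the paper. For rectangular $\mu$, a related smoothness theorem was proved by Kothari and Mundinger \cite{KM}.

\begin{proposition}\label{prop:admissible}
For $b\ge2$, the map $L^b_\mu\to L^{b-1}_\mu$ is an $M_\mu$-equivariant torsor under a representation of $M_\mu$. The scheme $L^1_\mu$ is a point.
\end{proposition}

\begin{proof}
Two admissible extensions of a $(b-1)$-bud differ by a $d$-tuple of homogeneous symmetric cocycles whose $i$-th entry lies in $J_i(u)+J_i(v)$. These tuples form a representation of $M_\mu$. So it suffices to show that an admissible $(b-1)$-bud over a $k$-algebra $A$ has an admissible extension.

Choose any extension $f$, by Theorem~\ref{thm:lazard}. Write $f_i=g_i+c_i$, where $g_i\in J_i(u)+J_i(v)$ and no monomial of $c_i$ lies in this ideal. Then $c_i$ is symmetric and homogeneous of degree $b$. Fix $i$, and compute in the quotient $\bar A$ of $A[u,v,w]$ by $J_i(u)+J_i(v)+J_i(w)$ and by the terms of degree $>b$. Since $q_{ij}$ is a power of $p$ and $q_{ij}q_{jl}\ge q_{il}$, we have
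\[
f_j(u,v)^{q_{ij}}=c_j(u,v)^{q_{ij}}\quad\text{in }\bar A\ .
\]
Let $m$ be a monomial of $g_i$ of degree at least $2$. If some $v_j^{q_{ij}}$ divides $m$, then $m(f(u,v),w)=0$ in $\bar A$. Otherwise some $u_j^{q_{ij}}$ divides $m$. Then $m(f(u,v),w)$ is equal in $\bar A$ to a polynomial of order at least $(b-1)q_{ij}+\deg m>b$, so it vanishes again. The linear part of $g_i$ is $u_i+v_i$. It follows that
\[
f_i(f(u,v),w)=c_i(u,v)+c_i(u+v,w)\quad\text{in }\bar A\ .
\]
In the same way $f_i(u,f(v,w))=c_i(v,w)+c_i(u,v+w)$. By associativity, $c_i$ is a symmetric cocycle modulo $J_i$. Lemma~\ref{lem:cocycle} provides a homogeneous symmetric cocycle $\tilde c_i\in A[u,v]$ congruent to $c_i$ modulo $J_i(u)+J_i(v)$. The bud $(f_i-\tilde c_i)_i$ is the required extension.
\end{proof}

\subsection{The stratification}\label{ss:strata}

Fix $n\ge0$ and $b\coloneqq3dp^{n+1}$. The $b$-bud of a formal group law then determines the group scheme $X[F^{n+1}]$. Write $L\coloneqq L^b$ and $L_\mu\coloneqq L_\mu^b$. Let $\Gamma$ be the group of changes of coordinates fixing the origin, modulo terms of degree $>b$. It acts on $L$, and on the Hilbert scheme $\mathsf{Hilb}$ of subschemes of length $p^n$ of $\Spec k[u]/(u_1^{p^n},\dots,u_d^{p^n})$. Let
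\[
Y_n\subset L\times\mathsf{Hilb}
\]
be the closed subscheme of pairs for which the subscheme is a subgroup. A formal group $X$ over $T$ defines a map $T\to[L/\Gamma]$, and $\Sub_n(X)$ is the pullback of $[Y_n/\Gamma]$.

A formal group over $k$ is \textit{ordinary} if the $p$-th power map of its Lie algebra is bijective, or equivalently if it is isomorphic to $\widehat{\mathbb G}_m^d$. The ordinary buds thus form a dense open $\Gamma$-orbit in $L$. Let $\fS_\mu\subset\fS_d$ be the stabilizer of $\mu$, and let $\Q[x]_j$ be the space of forms of degree $j$ in $x_1,\dots,x_d$.

\begin{proposition}\label{prop:strata}
We have $\dim Y_n=\dim L$, and the non-ordinary locus of $Y_n$ has smaller dimension. For every $j\in\Z$,
\[
\dim_\Q\CH^\Gamma_{\dim L-j}(Y_n)\le\sum_{|\mu|=n}\dim_\Q\Q[x]_j^{\fS_\mu}\ .
\]
\end{proposition}

\begin{proof}
Let $G_\mu$ be the subscheme with ideal $(u_1^{p^{\mu_1}},\dots,u_d^{p^{\mu_d}})$. A subgroup of order $p^n$ of a formal group over $k$ is isomorphic, as a scheme, to $G_\mu$ for a unique $\mu$ with $|\mu|=n$ \cite[III, \S3, 6.3]{DG}. Two embeddings of a local finite scheme in the formal disk differ by a change of coordinates. Hence $Y_n$ is the disjoint union of the locally closed subsets $Y_\mu$ lying over the orbits $\Gamma\cdot G_\mu\subset\mathsf{Hilb}$.

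For a polynomial $g$ with coefficients in $k$, the power $g^{p^{\mu_i}}$ lies in the ideal of $G_\mu$ if and only if $g\in J_i(u)$. Consequently the reduced stabilizer of $G_\mu$ is
\[
\Gamma_\mu=\{g\in\Gamma: g_i\in J_i(u)\text{ for all }i\}\ ,
\]
a semidirect product of $M_\mu$ and a smooth connected unipotent group. For the same reason, $G_\mu$ is closed under a group law $f$ over $k$, and hence is a subgroup, if and only if $f$ is $\mu$-admissible. The map $\Gamma/\Gamma_\mu\to\Gamma\cdot G_\mu$ is a finite universal homeomorphism, and therefore so is
\[
\Gamma\times^{\Gamma_\mu}L_\mu\longrightarrow Y_\mu\ .
\]

By Proposition~\ref{prop:admissible}, $Y_\mu$ is irreducible. It meets the ordinary locus, because the law $f_i=u_i+v_i+u_iv_i$ is admissible. So it dominates $L$. The group $\widehat{\mathbb G}_m^d$ has finitely many subgroups of order $p^n$, whence $\dim Y_\mu=\dim L$. This proves the assertions on dimensions.

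Finite universal homeomorphisms induce isomorphisms on rational Chow groups. Using homotopy invariance, first for the unipotent radical of $\Gamma_\mu$ and then for the torsors of Proposition~\ref{prop:admissible}, we obtain
\[
\CH^\Gamma_{\dim L-j}(Y_\mu)\simeq\CH^j_{\Gamma_\mu}(L_\mu)\simeq\CH^j_{M_\mu}(L_\mu)\simeq\CH^j_{M_\mu}(\Spec k)=\Q[x]_j^{\fS_\mu}\ .
\]
The inequality follows from the localization sequence.
\end{proof}

\section{The convolution algebra of isogenies}\label{s:algebra}

In this section we define $\cH$ and compute it. The stack of formal groups is not of finite type, so we describe cycle classes by the operations they induce on families.

\subsection{The convolution product}

\begin{definition}
An element $z\in\cH_n^j$ assigns to every formal group $X$ over a quasi-projective $k$-scheme $T$ a bivariant class
\[
z_X\in\CH^j(\Sub_n(X)\to T)\ ,
\]
compatibly with isomorphisms of formal groups and with base change.
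\end{definition}

Let $G$ be the universal subgroup over $\Sub_m(X)$. Taking preimages under $X\to X/G$ defines a proper map $\kappa\colon\Sub_n(X/G)\to\Sub_{m+n}(X)$. For $z\in\cH_m^i$ and $z'\in\cH_n^j$ we define $z\ast z'\in\cH^{i+j}_{m+n}$ by
\[
(z\ast z')_X\coloneqq\kappa_\ast\big(z'_{X/G}\cdot z_X\big)\ .
\]
This product is associative. Indeed, by the bivariant axioms, both bracketings of $z\ast z'\ast z''$ equal the pushforward of $z''_{X/G_2}\cdot z'_{X/G_1}\cdot z_X$ from the scheme of flags $G_1\subset G_2\subset G_3$.

\begin{lemma}\label{lem:finite-level}
There is an injective linear map $\cH^j_n\to\CH^\Gamma_{\dim L-j}(Y_n)$.
\end{lemma}

\begin{proof}
Call a map $T\to[L/\Gamma]$ a bud on $T$, and suppose first that $T$ is affine. A pointed formal Lie variety over $T$, or a truncation of one, can then be identified with the corresponding neighborhood of the zero section in its tangent bundle, and such identifications extend from one order to the next. By Theorem~\ref{thm:lazard}, the extensions of a group law to the next order form a torsor under a vector bundle. On an affine scheme such a torsor has sections, and sections over closed subschemes extend. Hence every bud on $T$ comes from a formal group. Moreover, any two such formal groups are the fibers at $0$ and $1$ of a formal group over $T\times\Spec k[\tau]$ with constant bud. By homotopy invariance, the operation $z_X\colon\CH_\ast(T)\to\CH_{\ast-j}(\Sub_n(X))$ depends only on the bud of $X$.

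Every quasi-projective $T$ admits a torsor under a vector bundle whose total space is affine \cite{Jouanolou}. Given a bud on $T$, choose a torsor $T'\to T$ under a vector bundle on which the bud comes from a formal group, and transport the operation from $T'$ to $T$ by homotopy invariance. Two choices can be compared on a common affine cover of the same kind, so the result is independent of the choice. The construction commutes with base change. Thus $z$ extends to a bivariant class for $[Y_n/\Gamma]\to[L/\Gamma]$.

Evaluate this class on the smooth quasi-projective approximations $T_U\coloneqq(L\times U)/\Gamma$, where $U$ is an open subset of a representation with complement of high codimension. This gives an element of $\CH^\Gamma_{\dim L-j}(Y_n)$. If it is zero, then the bivariant class over $T_U$ is zero, because $T_U$ is smooth. For any bud on $T$, the scheme $T\times_{[L/\Gamma]}T_U$ is an open subset of a vector bundle on $T$, with complement of arbitrarily high codimension in each fiber. Pullback to it is then injective on the Chow groups in question. Hence $z=0$.
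\end{proof}

Let $\bD^j_n\subset\bD$ be the part of degree $n$ in the $\varphi_i$ and of degree $j$ in the $x_i$. The monomials $x^a\varphi^b$ form a basis of $\bA$, so
\[
\bD_n^j=\Big(\bigoplus_{\nu\in\Z_{\ge0}^d,\ |\nu|=n}\Q[x]_j\,\varphi^\nu\Big)^{\fS_d}\simeq\bigoplus_{|\mu|=n}\Q[x]_j^{\fS_\mu}\ .
\]
Proposition~\ref{prop:strata} and Lemma~\ref{lem:finite-level} now give:

\begin{corollary}\label{cor:upper}
For all $n$ and $j$ we have $\dim\cH^j_n\le\dim\bD^j_n$.
\end{corollary}

\subsection{The action on characteristic classes}

The classes $c_r=c_r(\Lie X)\in\cH^r_0$ are algebraically independent, as one sees on the additive formal groups of vector bundles. By Corollary~\ref{cor:upper} they generate $\cH_0$. So $\cH_0=\Q[x]^{\fS_d}$, where the $x_i$ are the Chern roots of $\Lie X$. The algebra $\cH$ acts on $\cH_0$ from the left by
\[
(z\cdot g)_X\coloneqq s_\ast(g_{X/G}\cdot z_X)\ ,\qquad s\colon\Sub_n(X)\to T\ .
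\]

\begin{construction}\label{con:E}
Let $0\le r\le d$. Let $\pi\colon\mathsf{Gr}\to T$ be the Grassmannian of rank $r$ subbundles of $\Lie X$, with tautological subbundle $\cK$ and quotient $\cQ$. Since $\Lie X$ is abelian, its $p$-th power map is Frobenius-linear. It induces a section of $\Hom(F^\ast\cK,\cQ)$, whose zero scheme $Z_r$ parameterizes restricted subalgebras. Locally free restricted Lie algebras correspond to group schemes of height at most one \cite[VII$_{\mathrm A}$, \S7]{SGA3}. We thus obtain a proper map $Z_r\to\Sub_r(X)$ with $\Lie G=\cK$. We define $\sE_r\in\cH^0_r$ as the composition of $\pi^\ast$, the localized top Chern class of this section, and the pushforward to $\Sub_r(X)$.
\end{construction}

The algebra $\bA^{\otimes d}$ acts on $\Q[x]$: the element $x_i$ acts by multiplication, and $\varphi_i$ by the substitution $x_i\mapsto px_i$. The subalgebra $\bD$ preserves the space $\Delta\cdot\Q[x]^{\fS_d}$ of alternating polynomials, where $\Delta\coloneqq\prod_{i<j}(x_j-x_i)$. For $I\subset\{1,\dots,d\}$, put $\varphi_I\coloneqq\prod_{i\in I}\varphi_i$.

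\begin{proposition}\label{prop:macdonald}
For $g\in\Q[x]^{\fS_d}$ we have
\[
\sE_r\cdot g=\sum_{|I|=r}\ \prod_{i\in I,\,j\notin I}\frac{x_j-px_i}{x_j-x_i}\ \varphi_I(g)
=p^{-\binom r2}\,\Delta^{-1}\,e_r(\varphi_1,\dots,\varphi_d)(\Delta g)\ .
\]
\end{proposition}

Up to normalization, these are the operators of \cite[Chapter~VI, \S3]{Macdonald} with both parameters equal to $p$.

\begin{proof}
Over $Z_r$, the Frobenius of $X/G$ factors as $X/G\to X^{(p)}\to X^{(p)}/G^{(p)}$. This gives an exact sequence of groups of height at most one
\[
0\longrightarrow X[F]/G\longrightarrow(X/G)[F]\longrightarrow G^{(p)}\longrightarrow0\ ,
\]
and hence an exact sequence of vector bundles $0\to\cQ\to\Lie(X/G)\to F^\ast\cK\to0$. Suppose that $\cK$ has Chern roots $(x_i)_{i\in I}$ and $\cQ$ has Chern roots $(x_j)_{j\notin I}$. Then $g_{X/G}$ is the restriction of $\varphi_I(g)$, and the top Chern class of $\Hom(F^\ast\cK,\cQ)$ is $\prod(x_j-px_i)$. The relative tangent bundle of $\pi$ is $\Hom(\cK,\cQ)$. So $\pi_\ast$ is computed by dividing by $\prod(x_j-x_i)$ and summing over $I$. This is the first equality. The second follows from
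\[
\frac{\varphi_I(\Delta)}{\Delta}=p^{\binom r2}\prod_{i\in I,\,j\notin I}\frac{x_j-px_i}{x_j-x_i}\ .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:D}
The algebra $\bD$ is generated by the elements $e_r(x)$ and $e_r(\varphi)$. It acts faithfully on $\Delta\cdot\Q[x]^{\fS_d}$.
\end{lemma}

\begin{proof}
The elements $P_{a,b}\coloneqq\sum_ix_i^a\varphi_i^b$ generate $\bD$. The $P_{a,0}$ are polynomials in the $e_r(x)$, and the $P_{0,b}$ are polynomials in the $e_r(\varphi)$. The others are obtained from $[P_{0,b},P_{a,0}]=(p^{ab}-1)P_{a,b}$.

Suppose that $\sum_\nu f_\nu(x)\varphi^\nu$ acts by zero. Then $\sum_\nu f_\nu\,\varphi^\nu(\Delta)\,\varphi^\nu(g)=0$ for every symmetric $g$. The ring homomorphisms $\varphi^\nu\colon\Q[x]^{\fS_d}\to\Q(x)$ are pairwise distinct, since they differ on $x_1+\dots+x_d$. By linear independence of characters, all $f_\nu$ vanish.
\end{proof}

\begin{theorem}\label{thm:formal}
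The assignments $c_r\mapsto e_r(x)$ and $p^{\binom r2}\sE_r\mapsto e_r(\varphi)$ define an isomorphism of bigraded algebras $\cH\simeq\bD$. The action of $\cH$ on $\cH_0$ is faithful.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:D}, conjugation by $\Delta$ embeds $\bD$ in $\End_\Q(\cH_0)$. Let $\cH'\subset\cH$ be the subalgebra generated by the $c_r$ and the $\sE_r$. By Proposition~\ref{prop:macdonald} and Lemma~\ref{lem:D}, the action on $\cH_0$ maps $\cH'$ onto $\bD$, by the stated assignments. These preserve both degrees. Together with Corollary~\ref{cor:upper}, this gives
\[
\dim\bD^j_n\le\dim(\cH')^j_n\le\dim\cH^j_n\le\dim\bD^j_n<\infty\ .
\]
Therefore $\cH'=\cH$, and $\cH\to\bD$ is bijective.
\end{proof}

\begin{remark}
In particular, there are canonical classes $P_{a,b}\in\cH^a_b$ which satisfy the relations of the quantum torus Lie algebra, independently of $d$:
\[
[P_{a,b},P_{a',b'}]=(p^{a'b}-p^{ab'})\,P_{a+a',\,b+b'}\ .
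\]
\end{remark}

\section{Covariants of Frobenius--Lefschetz pairs}\label{s:covariants}

We now show that $\cE$ is obtained from $\bD$ by adjoining the Hecke algebra and imposing relations of degree zero only. This is what will allow us to construct its action by computing on the ordinary locus.

\subsection{Generators and relations}

Fix $h\ge d$. Let
\[
R\coloneqq\cO(\GL_h)^{\GL_h}=\Q[a_1,\dots,a_h,a_h^{-1}]\ ,\qquad\chi(Z)\coloneqq\sum_{j=0}^h(-1)^ja_jZ^{h-j}\ ,
\]
where $a_j=\tr\Lambda^j\Phi$. Put $\bA^\pm\coloneqq\bA[\varphi^{-1}]$ and $\bB_m\coloneqq R\otimes((\bA^\pm)^{\otimes m})^{\fS_m}$. For $0\le m\le d$, let
\[
I_m\subset R[\varphi_1^{\pm1},\dots,\varphi_m^{\pm1}]^{\fS_m}
\]
be the ideal generated by the coefficients of the remainder of $\chi(Z)$ on division by $\prod_{i\le m}(Z-\varphi_i)$. The quotient by $I_m$ is the coordinate ring of pairs of monic polynomials of degrees $m$ and $h-m$ with invertible constant terms. Hence $I_m$ is the kernel of the map to $\Q[\alpha_1^{\pm1},\dots,\alpha_h^{\pm1}]$ given by $a_j\mapsto e_j(\alpha)$ and $\varphi_i\mapsto\alpha_i$. Since diagonalizable matrices are dense, this means that
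\begin{equation}\label{eq:Im}
I_m\text{ consists of the elements which act by zero on }\Lambda^mV\text{ for every }\Phi\ .
\end{equation}
The substitution $x\mapsto N$, $\varphi\mapsto\Phi$ defines a homomorphism $\mathsf{ev}\colon\bB_d\to\cE$.

\begin{proposition}\label{prop:presentation}
The map $\mathsf{ev}$ is surjective, and its kernel is the two-sided ideal $J$ generated by $I_d$.
\end{proposition}

\begin{proof}
By \eqref{eq:Im}, $J$ lies in the kernel. Let $\varepsilon_m\in\Q[\fS_m]$ be the idempotent antisymmetrizer, and let $\Av$ denote averaging over the permutations of the tensor factors.

\textit{Step 1: the fundamental theorems.} We use the first and second fundamental theorems of invariant theory in the following form \cite{Procesi}. The equivariant polynomial maps $\gl_h^{\,r}\to\End(V^{\otimes d})$ are spanned by diagrams. A diagram has $d$ strands joining the inputs to the outputs, together with some closed loops, all labelled by words in the $r$ matrices. A loop stands for a trace, and an empty loop has the value $h$. The linear relations between diagrams are spanned by the diagrams in which $h+1$ strands pass through a box containing $\varepsilon_{h+1}$. After polarization, this is the statement that $\Q[\fS_n]\to\End_{\GL_h}(V^{\otimes n})$ is surjective with kernel generated by $\varepsilon_{h+1}$.

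View $\cV$ as the subscheme of $\gl_h^{\,3}$ defined by the entries of $\Phi N-pN\Phi$, $\Phi\Psi-1$ and $\Psi\Phi-1$. By linear reductivity, every covariant on $\cV$ extends to $\gl_h^{\,3}$. For the same reason, the covariants which vanish on $\cV$ are spanned by diagrams with one of these three expressions inserted in a label. So the description above remains valid on $\cV$, with labels in $\bA^\pm$. The identity
\begin{equation}\label{eq:commutator}
[\varphi,x^a\varphi^{b-1}]=(p^a-1)\,x^a\varphi^b
\end{equation}
shows that a loop labelled $x^a\varphi^b$ with $a>0$ is zero. The remaining loops evaluate to generators of $R$.

Now multiply by $\varepsilon_d$ on both sides. For $y\in R\otimes(\bA^\pm)^{\otimes d}$ we have $\varepsilon_d\,y\,\varepsilon_d=\Av(y)\,\varepsilon_d$. We conclude that $\mathsf{ev}$ is surjective, and that its kernel is spanned over $R$ by the antisymmetrizations of diagrams with a box.

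In such a diagram, say $m\le d$ of the strands leaving the box reach an output. The other $l\coloneqq h+1-m$ return to the box, with labels $y_1,\dots,y_l$. The formal partial trace of $\varepsilon_{h+1}(1^{\otimes m}\otimes y_1\otimes\dots\otimes y_l)$ over the last $l$ factors is antisymmetric on both sides. It is therefore of the form $\rho(y_1,\dots,y_l)\,\varepsilon_m$, where $\rho$ is a symmetric multilinear map with values in $\bB_m$. The labels on the $m$ incoming and the $m$ outgoing strands may be symmetrized, because $\varepsilon_d$ absorbs $\varepsilon_m$. Thus the kernel of $\mathsf{ev}$ is spanned by the elements
\begin{equation}\label{eq:relations}
\Av\big(\beta\,\rho(y_1,\dots,y_l)\,\beta'\otimes c\big)\ ,\qquad\beta,\beta'\in\bB_m\ ,\quad c\in(\bA^\pm)^{\otimes(d-m)}\ .
\end{equation}

\textit{Step 2: the values of $\rho$ lie in $\bB_mI_m\bB_m$.} If all $y_i$ belong to $\Q[\varphi^{\pm1}]$, then $\rho(y_1,\dots,y_l)\in I_m$ by \eqref{eq:Im}, since $\Lambda^{h+1}V=0$. Let $y\in\bA^\pm$ be arbitrary and let $\hbar$ be a central formal variable. By \eqref{eq:commutator} we have $\bA^\pm=\Q[\varphi^{\pm1}]\oplus[\varphi,\bA^\pm]$. Proceeding order by order in $\hbar$, we find $g\in1+\hbar\bA^\pm[[\hbar]]$ and $y_0\in\Q[\varphi^{\pm1}][[\hbar]]$ with $\varphi+\hbar y=gy_0g^{-1}$. The element $g^{\otimes(h+1)}$ commutes with $\varepsilon_{h+1}$, and the partial trace is cyclic in the traced factors. Hence
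\[
\rho(\varphi+\hbar y,\dots,\varphi+\hbar y)=g^{\otimes m}\,\rho(y_0,\dots,y_0)\,(g^{-1})^{\otimes m}\ .
\]
All coefficients of the right-hand side lie in $\bB_mI_m\bB_m$. The coefficient of $\hbar^l$ on the left is $\rho(y,\dots,y)$. The claim follows by polarization.

\textit{Step 3: the remaining strands.} Let $K$ be the set of $z\in\bB_m$ such that $\Av(z\otimes c)\in J$ for all $c\in(\bA^\pm)^{\otimes(d-m)}$. It is an $R$-submodule. For $y\in\bA^\pm$ we have
\[
\Av(y^{(m)}z\otimes c)=y^{(d)}\Av(z\otimes c)-\Av(z\otimes y^{(d-m)}c)\ ,
\]
and similarly for multiplication on the right. The $y^{(m)}$ generate $\bB_m$ over $R$, so $K$ is a two-sided ideal.

If $\prod_{i\le d}(Z-\varphi_i)$ divides $\chi$, then so does $\prod_{i\le m}(Z-\varphi_i)$. Hence for $z\in I_m$ we can write $z\otimes1=\sum_\nu z_\nu g_\nu$, with $z_\nu\in I_d$ and $g_\nu\in R[\varphi_1^{\pm1},\dots,\varphi_d^{\pm1}]$. Then
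\[
\Av(z\otimes c)=\sum_\nu z_\nu\,\Av\big(g_\nu(1\otimes c)\big)\in J\ .
\]
So $K$ contains $\bB_mI_m\bB_m$. By Step 2, all the elements \eqref{eq:relations} lie in $J$.
\end{proof}

\subsection{Reducedness}

The following known fact (see \cite[\S2]{Hellmann}) allows one to check identities in $\cE$ on complex points.

\begin{lemma}\label{lem:reduced}
The scheme $\cV$ is reduced.
\end{lemma}

\begin{proof}
We may work over $\C$. The matrix $N$ is conjugate to $pN$, hence nilpotent. For fixed $N$, the possible $\Phi$ form a coset of the centralizer of $N$, which is connected. So each nilpotent orbit contributes an irreducible piece of dimension $h^2$, and $\cV$ is a complete intersection. It remains to find a smooth point of $\cV$ on each piece. Let $\gl_h=\bigoplus\mathfrak g_i$ be the grading given by an $\mathfrak{sl}_2$-triple with $N\in\mathfrak g_2$. Choose $\Phi$ acting on $\mathfrak g_i$ by $p^{i/2}$. The differential of $(\Phi,N)\mapsto\Phi N\Phi^{-1}-pN$ at this point has image $[\gl_h,N]+\bigoplus_{i\ne2}\mathfrak g_i$. This is all of $\gl_h$, because $\mathfrak g_2=[\mathfrak g_0,N]$.
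\end{proof}

\section{Isogeny correspondences on Shimura varieties}\label{s:shimura}

In this section we combine Theorem~\ref{thm:formal} and Proposition~\ref{prop:presentation}. We first isolate the properties of Shimura varieties which enter the argument.

\subsection{Hecke families}

Let $\cS$ be a smooth projective scheme of pure relative dimension over $W(k)$, with special fiber $S$. Let $X$ be a $p$-divisible group over $\cS$, of height $h$ and of dimension $d\ge1$ along $S$. Let $s\colon\Isog_n\to\cS$ be the projective scheme of finite locally free subgroups $G\subset X[p^n]$ of order $p^n$.

\begin{definition}
We say that $(\cS,X)$ is a \textit{Hecke family} if it comes with morphisms $t\colon\Isog_n\to\cS$ and isomorphisms $t^\ast X\simeq X/G$, and the following conditions hold.
\begin{enumerate}
\item We have $t(\xi,0)=\xi$ and $t(t(\xi,G_1),G_2/G_1)=t(\xi,G_2)$, compatibly with the given isomorphisms.
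\item The map $\xi\mapsto t(\xi,X[p])$ is an automorphism of $\cS$.
\item For every $\xi\in S(k)$, the completion of $S$ at $\xi$ is formally smooth over the deformation space of $X_\xi$ in characteristic $p$.
\end{enumerate}
\end{definition}

\begin{example}\label{ex:shimura}
Consider a PEL datum of type A which is unramified at $p$, with hyperspecial level at $p$ and neat level away from $p$. Let $\cS$ be the smooth moduli scheme of \cite[\S5]{KottwitzJAMS} over $W(k)$, and assume that it is projective. Let $\mathfrak p$ be a prime of the CM field with completion $\Q_p$, so that $\mathfrak p\ne\bar{\mathfrak p}$. If $A$ is the universal abelian scheme, then $A[\mathfrak p^\infty]$ is a power of a $p$-divisible group $X$, by Morita equivalence.

Given $G\subset X$, modify $A$ by the quasi-isogeny which is induced by $X\to X/G$ at $\mathfrak p$, by the inverse of its dual at $\bar{\mathfrak p}$, and by the identity at the other primes. The endomorphisms, the prime-to-$p$ polarization and the level structure carry over. This defines $t$, and conditions (1) and (2) are immediate. By the Serre--Tate theorem, the deformation space of $X_\xi$ is a direct factor of the completion of $S$ at $\xi$, and the other factor is formally smooth. So $(\cS,X)$ is a Hecke family.
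\end{example}

From now on $(\cS,X)$ is a Hecke family. Put
\[
\cC^j\coloneqq\bigoplus_n\CH^j(\Isog_{n,k}\xrightarrow{s}S)=\bigoplus_n\CH_{\dim S-j}(\Isog_{n,k})\ .
\]
As in \S\ref{s:algebra}, the formula $z\ast z'\coloneqq\kappa_\ast(t^\ast z'\cdot z)$ makes $\cC\coloneqq\bigoplus_j\cC^j$ a graded algebra. Since $S$ is smooth, $t^\ast z'\cdot z$ is the refined pullback of $z\times z'$ along the diagonal of $S$. Hence
\[
(s,t)_\ast\colon\cC\longrightarrow\CH^{\dim S+\ast}(S\times S)
\]
is a homomorphism to the ring of correspondences. Our convention is that a correspondence acts by pulling back from the second factor and pushing forward to the first.

Let $\widehat X$ be the formal group of $X|_S$. Then $\Sub_n(\widehat X)$ is a closed subscheme of $\Isog_{n,k}$, on which $t^\ast\widehat X\simeq\widehat X/G$. Evaluation at $\widehat X$ therefore gives a homomorphism $\cH\to\cC$. We keep the notation $c_r$ and $\sE_r$ for the images of these classes.

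Finally, the subgroups of $X[p]$ form an open and closed subscheme of the generic fiber of $\Isog_j$, finite \'etale over the generic fiber of $\cS$. We let $\sT_j\in\cC^0$ be the specialization of its fundamental class \cite[\S20.3]{Fulton}.

\subsection{Cycles of top dimension}\label{ss:top}

The results of this subsection are variants of those in \cite{Wedhorn,Moonen}.

\begin{lemma}\label{lem:density}
The scheme $\Isog_{n,k}$ is finite over the ordinary locus of $S$. Its part over the non-ordinary locus has dimension less than $\dim S$.
\end{lemma}

\begin{proof}
An ordinary $p$-divisible group over $k$ has finitely many subgroups of each order, which gives the first assertion.

We claim that the map $S\to[L/\Gamma]$ classifying the bud of $\widehat X$ is smooth. Let $A'\to A$ be a surjection of Artinian local $k$-algebras with residue field $k$. Suppose given an $A$-point of $S$, and a lift of its bud to $A'$. By Theorem~\ref{thm:lazard}, this lift comes from a lift $\widehat X'$ of $\widehat X_A$. Over Artinian rings, formal groups of finite height are the same as connected $p$-divisible groups \cite[Chapter~II]{Messing}. So $\widehat X'$ defines a lift of the connected part $X^0_A$. The \'etale quotient of $X_A$ is a power of $\Q_p/\Z_p$, and extensions of $\Q_p/\Z_p$ by $X_A^0$ are classified by $\widehat X(A)$ \cite[Appendix]{Messing}. The map $\widehat X'(A')\to\widehat X(A)$ is surjective, so $X_A$ has a lift with formal group $\widehat X'$. Condition (3) now lifts the point of $S$, and the claim follows.

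By Proposition~\ref{prop:strata}, the non-ordinary locus of each $\Sub_m(\widehat X)$ thus has dimension less than $\dim S$. Stratify $\Isog_{n,k}$ by reduced locally closed subschemes on which $G[F^n]$ is flat of constant order $p^m$. On each of them, $G\mapsto G[F^n]$ is a morphism to $\Sub_m(\widehat X)$ over $S$. Its fibers are finite, because over $k$ the group $G$ is the product of $G[F^n]$ and a subgroup of the finite group $X[p^n](k)$. This proves the second assertion.
\end{proof}

\begin{proposition}\label{prop:congruence}
The elements $\sT_j$ and $\sE_r$ generate a commutative subalgebra of $\cC$. Over this subalgebra,
\[
\sum_{r=0}^d(-1)^rp^{\binom r2}\,\sE_r\,Z^{d-r}\quad\text{divides}\quad\sum_{j=0}^h(-1)^jp^{\binom j2}\,\sT_j\,Z^{h-j}\ .
\]
Moreover, the $\sT_j$ commute with the $c_r$.
\end{proposition}

\begin{proof}
For $z\in\cC^0$ and an ordinary point $\xi\in S(k)$, write
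\[
z\cap[\xi]=\sum_{G\subset X_\xi}\wt_z(\xi,G)\,[G]\ .
\]
By Lemma~\ref{lem:density}, $z$ is a linear combination of irreducible components which are generically finite over components of $S$. Taking $\xi$ general, we see that $\wt_z$ determines $z$. By definition of the product,
\[
\wt_{z\ast z'}(\xi,G)=\sum_{G_1\subset G}\wt_z(\xi,G_1)\,\wt_{z'}(t(\xi,G_1),G/G_1)\ .
\]
On weights which depend only on the isomorphism class of $G$, this is the Hall product for products of multiplicative and \'etale $p$-groups. That Hall algebra is the tensor square of the Hall algebra of finite abelian $p$-groups, so it is commutative \cite[Chapter~II]{Macdonald}. Let $\mathsf m_r$ and $\mathsf u_i$ be the characteristic functions of $\mu_p^r$ and $(\Z/p)^i$.

At an ordinary point, the scheme $Z_r$ of Construction~\ref{con:E} is the reduced set of $\mathbb F_p$-points of a Grassmannian. Hence $\sE_r$ has weight $\mathsf m_r$.

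To compute the weight of $\sT_j$, lift $\xi$ to a $W(k)$-point of $\cS$. Specialization commutes with refined pullback to this point. So $\wt_{\sT_j}(\xi,G)$ is the number of subspaces of $\mathbb F_p^h$, the geometric generic fiber of $X[p]$, whose flat closure reduces to $G$. The reduction of a subspace records exactly its intersection with the multiplicative part $\mathbb F_p^d$ and its image in the \'etale quotient $\mathbb F_p^{h-d}$. There are $p^{i(d-r)}$ subspaces with a given intersection of dimension $r$ and a given image of dimension $i$. Hence $\sT_j$ has weight
\[
\mathsf t_j\coloneqq\sum_{r+i=j,\ r\le d,\ i\le h-d}p^{i(d-r)}\,\mathsf m_r\mathsf u_i\ .
\]
This proves commutativity. Since $\binom{r+i}2+i(d-r)=\binom r2+\binom i2+id$, we have
\[
\sum_j(-1)^jp^{\binom j2}\mathsf t_jZ^{h-j}
=\Big(\sum_{r\le d}(-1)^rp^{\binom r2}\mathsf m_rZ^{d-r}\Big)\Big(\sum_{i\le h-d}(-1)^ip^{\binom i2+id}\mathsf u_iZ^{h-d-i}\Big)\ .
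\]
The coefficients of the remainder of the division in the statement therefore have weight zero, and so they vanish.

By formal GAGA, $\Lie X$ is a vector bundle on $\cS$, and the isogeny induces a map $s^\ast\Lie X\to t^\ast\Lie X$ on $\Isog_j$. Where $G\subset X[p]$, multiplication by $p$ factors through the isogeny, so this map is an isomorphism on the generic fiber. Chern classes commute with specialization. Hence $c_r\ast\sT_j=\sT_j\ast c_r$.
\end{proof}

\subsection{The action on the Chow motive}\label{ss:proofs}

\begin{theorem}\label{thm:shimura}
For every Hecke family there is a unique homomorphism of graded algebras $\cE\to\CH^{\dim S+\ast}(S\times S)$ satisfying \eqref{eq:assignment}.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:formal} gives a homomorphism $\bD\to\cC$, whose image is generated by the $c_r$ and the $\sE_r$. By Proposition~\ref{prop:congruence}, the $\sT_j$ commute with this image and with each other. Sending $a_j$ to $p^{\binom j2}\sT_j$ and applying $(s,t)_\ast$, we obtain a graded homomorphism
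\[
\Q[a_1,\dots,a_h]\otimes\bD\longrightarrow\CH^{\dim S+\ast}(S\times S)\ .
\]
The image of $\sT_h$ is the graph of an automorphism, so it is invertible. Comparing constant terms in Proposition~\ref{prop:congruence}, we see that $\sE_d$ divides $\sT_h$ in a commutative subalgebra. So its image is invertible too. The algebra $\bB_d$ is obtained from the source by inverting the central element $a_h$ and the normal element $\varphi_1\cdots\varphi_d$. Hence the homomorphism extends to $\bB_d$. It kills $I_d$ by Proposition~\ref{prop:congruence}, and therefore factors through $\cE$ by Proposition~\ref{prop:presentation}.

The coefficients of $\Lambda^d(1+Z\Phi)$ and $\Lambda^d(1+ZN)$ are $\mathsf{ev}(e_r(\varphi))$ and $\mathsf{ev}(e_r(x))$. This gives \eqref{eq:assignment}. Uniqueness follows from Lemma~\ref{lem:D} and the surjectivity of $\mathsf{ev}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
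Let $(\Phi,N)\in\cV(\C)$, and let $(m_i)$ be the sizes of the Jordan blocks of $N$. The operator $\Phi$ preserves the kernels and images of the powers of $N$, and $N$ multiplies the eigenvalues of $\Phi$ by $p$. So the multiset $\alpha'$ of eigenvalues of $\Phi$ is a union of strings of lengths $m_i$.

In particular, if $N\ne0$ then $\prod_{i\ne j}(\alpha'_i-p\alpha'_j)=0$. For $r\ge1$, the product of this function with $\mathsf{ev}(e_r(x))$ thus vanishes at every point of $\cV$. It is zero in $\cE$ by Lemma~\ref{lem:reduced}, and (1) follows from Theorem~\ref{thm:shimura}.

For (2), complete $N$ to an $\mathfrak{sl}_2$-triple. The highest weight of $\Lambda^dV$ is the maximum of $\sum d_i(m_i-d_i)$ over the decompositions $d=\sum d_i$, so it is at most $\ell(\alpha')$. If $g\in\Q[x]^{\fS_d}$ is homogeneous of degree $n$, then $\mathsf{ev}(g)$ raises weights by $2n$. It therefore vanishes at $(\Phi,N)$ unless $\ell(\alpha')\ge n$.

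The set $\Sigma_n\coloneqq\{\alpha':\ell(\alpha')\ge n\}$ is closed in $\Spec R$ and defined over $\Q$, being a finite union of images of tori under finite maps. Assume $n>\ell(\alpha)$, and choose $a\in R$ which vanishes on $\Sigma_n$ but not at $\alpha$. By Lemma~\ref{lem:reduced} we have $a\cdot\mathsf{ev}(g)=0$ in $\cE$. Hence $a\cdot(g\gamma)=0$. Since $R$ is central in $\cE$, the class $g\gamma$ lies in the generalized eigenspace of $\alpha$, on which $a$ is invertible. Therefore $g\gamma=0$.
\end{proof}

\end{document}
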